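\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\wt}{\widetilde}
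\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periods and real multiplication cycles]
{On periods of Ginzburg-Jiang-Soudry representations of $Sp_{4n}(\BA)$
and real multiplication cycles on Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E/F$ be a quadratic extension of number fields with character $\eta$,
and let $\tau$ be a generic automorphic representation of $GL_{2n}$ of
symplectic type. First, we prove that the global Arthur packet of $Sp_{4n}$
with parameter $(\tau,2)\boxplus(1_{GL_1},1)$ supports a nonzero period over
$Sp_{2n}(E)$ if and only if $L(\frac12,\tau\otimes\eta)\neq0$. For $n=1$ this
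is a classical property of the Saito-Kurokawa lifting. Then we show that the
same central values govern the cohomology classes of the loci of abelian
varieties with real multiplication in Siegel modular varieties of genus $2n$.
This gives cases of the Hodge conjecture in codimension $n^2$, for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $F$ with ring of adeles $\BA$, a nontrivial character
$\psi$ of $F\bs\BA$, and a quadratic field extension $E=F(\sqrt d)$ with
quadratic character $\eta$. We write $[G]=G(F)\bs G(\BA)$ and
$\psi^c(x)=\psi(cx)$.

A Fourier coefficient on one group is sometimes a period on another. The
Saito-Kurokawa representations of $Sp_4(\BA)$ are the standard example. They
correspond to cuspidal representations of $\wt{Sp}_2(\BA)$, and their periods
over $SL_2(E)$ are Whittaker coefficients of the latter (\cite{O77},
\cite{PS83}). By the work of Waldspurger (\cite{W80}), these periods detect
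the central values of quadratic twists on $GL_2$. Geometrically they are
integrals over Humbert surfaces, which account for the divisor classes on
Siegel modular threefolds (\cite{We92}). All of this rests on the isomorphism
$PGSp_4\cong SO_5$ and on the theta kernel for $SO_5\times\wt{Sp}_2$.

Ginzburg, Jiang and Soudry (\cite{GJS12}) extended the correspondence to
$Sp_{4n}$ and $\wt{Sp}_{2n}$, with the automorphic descent of \cite{GRS11} in
place of the theta kernel. Liu (\cite{L13}) continued it to $Sp_{4mn}$ and
$\wt{Sp}_{4mn\pm2n}$. The purpose of this paper is to extend the statements on
periods, central values and algebraic cycles to $Sp_{4n}$.

Let $\tau=\tau_1\boxplus\cdots\boxplus\tau_r$, where the $\tau_i$ are distinct
irreducible unitary cuspidal representations of $GL_{2n_i}(\BA)$, each
$L(s,\tau_i,\wedge^2)$ has a pole at $s=1$, and $\sum n_i=n$. Denote by
$\Pi(\tau)$ the set of irreducible subrepresentations of $L^2([Sp_{4n}])$ with
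global Arthur parameter
\begin{equation}\label{param}
(\tau_1,2)\boxplus\cdots\boxplus(\tau_r,2)\boxplus(1_{GL_1},1).
\end{equation}
For $r=1$ this is the near equivalence class studied in \cite{GJS12}. We use
Arthur's classification \cite{Ar13} freely. It is now unconditional, by
\cite{AGIKMS} and \cite{HD26}.

Let $W$ be a symplectic space of dimension $4n$ over $F$, let $G=Sp(W)$, and
let
$$
X=\{J\in\End(W):\ \la Jx,y\ra=\la x,Jy\ra,\ J^2=d,\ \mathrm{tr}\,J=0\},
$$
with the action $J\cdot g=g^{-1}Jg$. Over any field $k\supset F$, a point
$J\in X(k)$ turns $W\otimes k$ into a free symplectic $E\otimes k$-module of
rank $2n$ whose trace form is $\la\,,\ra$. Hence $G(k)$ is transitive on
$X(k)$. Write $H_J$ for the stabilizer of $J$. Fix $J_0\in X(F)$, and put
$H=H_{J_0}\cong\mathrm{Res}_{E/F}Sp_{2n}$. Define
$$
\cP(\varphi)=\int_{[H]}\varphi(h)\,dh,\qquad
\Theta_\Phi(g)=\sum_{J\in X(F)}\Phi(J\cdot g),\quad
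\Phi\in C_c^\infty(X(\BA)).
$$

\begin{prop}\label{l2}
Each $\Theta_\Phi$ lies in $L^2([G])$. The period $\cP$ converges absolutely
and is continuous on the space of smooth vectors of $L^2([G])$.
\end{prop}

Let $L^2_H$ be the closure of the space of all $\Theta_\Phi$. An irreducible
$\pi\subset L^2([G])$ is called \emph{distinguished} if $\cP$ is nonzero on it.
Equivalently, $\pi$ is not orthogonal to $L^2_H$.

Let $\cD_\psi(\pi)$ be the descent of $\pi$ to $\wt{Sp}_{2n}(\BA)$, that is, the
space of its Fourier-Jacobi coefficients attached to $[(2n)1^{2n}]$. Our
normalizations are given in Section 3. For an $n$-tuple
$\chi=(\chi_1,\ldots,\chi_n)$ of unramified characters of $F_v^*$, consider the
normalized induced representations
$$
I(\chi)=\Ind^{Sp_{4n}(F_v)}\Big(\bigotimes_i\chi_i\circ{\det}_{GL_2}\Big),\qquad
\wt I(\chi)=\Ind^{\wt{Sp}_{2n}(F_v)}\Big(\gamma_{\psi^{-1}}\bigotimes_i\chi_i\Big),
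$$
where $\gamma_{\psi^c}$ is the Weil factor.

\begin{thm}\label{descent}
Let $\wt\pi$ be an irreducible genuine cuspidal automorphic representation of
$\wt{Sp}_{2n}(\BA)$. Then $\wt\pi$ is $\psi^{-d}$-generic if and only if there
is an irreducible $\pi\subset L^2_H$ such that $\cD_\psi(\pi)$ is not
orthogonal to $\wt\pi$. For such a $\pi$ and almost all $v$, if $\wt\pi_v$ is a
constituent of $\wt I(\chi_v)$, then $\pi_v$ is the unramified constituent of
$I(\chi_v)$.
\end{thm}

The first main result is the following criterion. It has no local hypotheses.

\begin{thm}\label{main}
(1) If $L(\frac12,\tau\otimes\eta)\ne0$, then $\Pi(\tau)$ has a distinguished
member. If in addition $L(\frac12,\tau_i)=0$ for all $i$, then it has a
distinguished cuspidal member.

(2) If $\Pi(\tau)$ has a distinguished member, then
$L(\frac12,\tau\otimes\eta)\neq0$.
\end{thm}

The closest earlier results concern the split form $Sp_{2n}\times Sp_{2n}$ of
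$H$, for which all periods of cusp forms vanish (\cite{AGR93}). Its periods of
residual representations are the starting point of the descent method
(\cite{GRS99}). Mao and Rallis (\cite{MR10}) used the descent of functions on
the split symmetric space to prove a relative trace identity, and Lapid and
Offen (\cite{LO18}) studied its distinguished spectrum. Lemma \ref{orbit} and
Proposition \ref{unfold} below are nonsplit versions of computations in
\cite{GRS99} and \cite{MR10}. Lemma \ref{pseudo} follows the method of
\cite{LO18}.

For the nonsplit pair, $p$-adic multiplicity one is due to Zhang (\cite{Z10}),
and Pollack, Wan and Zydor (\cite{PWZ21}) used the periods of the residues
attached to the Siegel parabolic subgroup. The difficulty in Theorem \ref{main}
lies with the cuspidal members. They are nearly equivalent to constituents of
Eisenstein series, so Hecke operators do not isolate them among all automorphic
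forms. Proposition \ref{l2} lets us avoid this problem by working in a Hilbert
space. For Part (2) we use the first occurrence of a theta lift in a Witt tower
that splits over $E$.

Next, let $F=\BQ$ and $d>0$. Let $\mathfrak H$ be the Siegel upper half space
of genus $2n$, and let $\BV_\lambda$ be the irreducible representation of $G$
with highest weight
$$
\lambda=(k_1,k_1,\ldots,k_n,k_n),\qquad k_1\geq\cdots\geq k_n\geq0.
$$
By the Cartan-Helgason theorem, these are exactly the highest weights for which
$\BV_\lambda^H\neq0$, and $\BV_\lambda^H$ is then a line. Choose generators
$v_J$ of the lines $\BV_\lambda^{H_J}$, equivariantly in $J$.

Let $\Gamma\subset G(\BQ)$ be a neat congruence subgroup. Each $J\in X(\BQ)$
defines a Hilbert-Siegel cycle $Z_J$ of codimension $n^2$ in
$\Gamma\bs\mathfrak H$, which parametrizes abelian varieties with real
multiplication by $E$. By invariant theory, $v_J$ is obtained from products of
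the forms $\la\cdot,\cdot\ra$ and $\la J\cdot,\cdot\ra$, which give divisor
classes. So the cycle with coefficients $Z_J\otimes v_J$ comes from an algebraic
cycle on a fibre power of the universal abelian scheme. The $Z_J$ form one of
the two families of Noether-Lefschetz loci of \cite{DL90}. For recent
modularity results on loci in the other family, see \cite{GGI26}.

Put
$$
\cH=\varinjlim_\Gamma H^{2n^2}_{(2)}(\Gamma\bs\mathfrak H,\BV_\lambda),
$$
realized by square-integrable harmonic forms, with $\BV_\lambda$ normalized to
have weight zero. The classes of the cycles $Z_J\otimes v_J$ lift naturally to
$\cH$ (Section 7). Let $\cZ_E\subset\cH$ be their span. Let $\cT_\lambda$ be
the set of those $\tau$ for which $\tau_\infty$ has Langlands parameter
$$
\bigoplus_{i=1}^n\Ind_{W_\BC}^{W_\BR}(z/|z|)^{w_i},\qquad w_i=2k_i+4(n-i)+3.
$$
For $\tau\in\cT_\lambda$, let $\cH_\tau\subset\cH$ be the contribution of
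$\Pi(\tau)$. The second main result is as follows.

\begin{thm}\label{hodge}
(1) For $\tau\in\cT_\lambda$, the $G(\BA_f)$-module $\cH_\tau$ is multiplicity
free and of Hodge type $(n^2,n^2)$, and
$$
\cZ_E\cap\cH_\tau\cong\bigoplus_{\pi\in\Pi(\tau)\ \mathrm{distinguished}}\pi_f .
$$
In particular, the real multiplication cycles for $E$ have a nonzero component
in $\cH_\tau$ if and only if $L(\frac12,\tau\otimes\eta)\neq0$.

(2) Suppose that $L(\frac12,\tau\otimes\eta)\ne0$ and that $\tau_p$ is a
principal series for every prime $p$. Then $\cH_\tau\subset\cZ_E$, so all of
$\cH_\tau$ is spanned by algebraic cycles.

(3) If $k_1>\cdots>k_n>0$, then $\cH=\bigoplus_{\tau\in\cT_\lambda}\cH_\tau$.
In this case (1) determines all Hecke eigensystems that occur in $\cZ_E$.
\end{thm}

\begin{rmk}
Cuspidal classes occur in $\cZ_E$ for every $n$, $E$ and $\lambda$. Take a large
prime $p$ inert in $E$, and newforms $g_i$ of level $p$ and weight $w_i+1$ with
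$L(\frac12,g_i)\neq0$ (\cite{IS00}). Each $\tau_i=g_i\otimes\eta$ has root
number $-1$, so Part (1) of Theorem \ref{main} applies.
\end{rmk}

\begin{rmk}
We do not prove that a given $\tau$ has a quadratic twist with nonzero central
value. This is not known in general, even when root numbers permit it. Nor do
we list all distinguished members of $\Pi(\tau)$, or treat the parameters
$(\tau,2m)\boxplus(1_{GL_1},1)$ of \cite{L13} with $m>1$.
\end{rmk}

The paper is arranged as follows. Proposition \ref{l2} is proved in Section 2.
Section 3 proves Theorem \ref{descent} up to a local lemma, which occupies
Section 4. Section 5 proves Theorem \ref{main} up to the cuspidal case of Part
(2), which is treated in Section 6. Section 7 proves Theorem \ref{hodge} up to
an archimedean lemma, which is proved in Section 8. The assumption $F=\BQ$ is
made only in the last two sections.

\section{Proof of Proposition \ref{l2}}

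Let $A$ be a maximal $F$-split torus of $H$. Its weights on $W$ are
$t_1^{\pm1},\ldots,t_n^{\pm1}$, each with multiplicity two. Its nonzero weights
on $\End(W)$ are the roots $t_i^{\pm1}t_j^{\pm1}$ and $t_i^{\pm2}$ of $H$, and
each of these has multiplicity two in $\fh$. Let $A^+$ be the set of $a$ with
real coordinates $t_1\ge\cdots\ge t_n\ge1$, embedded diagonally at the infinite
places. The modulus character of the minimal parabolic subgroup of $H$ is
$\delta(a)=\prod_{\alpha>0}|\alpha(a)|^2$, where $|\cdot|$ is the idele norm.

We claim that for every compact $C\subset X(\BA)$,
\begin{equation}\label{count}
\#\{J\in X(F):J\cdot a\in C\}\ll\delta(a)\,|t_1\cdots t_n|^{-2},\qquad a\in A^+.
\end{equation}
The $J$ being counted lie in a fixed lattice of $\End(W)$, and their components
of weight $\alpha$ have size $O(\alpha(a))$. So there is $T>1$ such that these
components vanish whenever $\alpha(a)<T^{-1}$. Let $A'$ be the connected kernel
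of the simple roots $\alpha$ with $\alpha(a)\le T$. Write $a=a'a''$ with
$a'\in A'\cap A^+$ and $a''$ bounded. Decompose $J=\sum J^{(\alpha)}$ under
$A'$.

The components of negative weight vanish. Hence $J^{(0)}\in X(F)$. It is
bounded, so it ranges over a finite set. For $\alpha>0$, the equation $J^2=d$
gives
$$
J^{(0)}J^{(\alpha)}+J^{(\alpha)}J^{(0)}
=-\sum_{\beta+\gamma=\alpha,\ \beta,\gamma>0}J^{(\beta)}J^{(\gamma)}.
$$
Let $\mathfrak s$ be the space of self-adjoint operators that anticommute with
$J^{(0)}$. Once the components of smaller height are fixed, $J^{(\alpha)}$ lies
in one coset of $\mathfrak s_\alpha$. This leaves
$O(|\alpha(a')|^{\dim\mathfrak s_\alpha})$ choices for it.

Since $E$ is a field, $(W,J^{(0)})$ has an $E$-basis of $A'$-eigenvectors with
weights $t_1^{\pm1},\ldots,t_n^{\pm1}$. The space $\mathfrak s$ is identified
with the space of skew-Hermitian forms on this $E$-space. So it contains the
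weights $t_i^{\pm1}t_j^{\pm1}$ twice and the weights $t_i^{\pm2}$ once.
Multiplying the bounds over all $\alpha>0$ gives \eqref{count}.

The function $|t_1\cdots t_n|^{-2}$ is integrable on $A^+$. By reduction theory,
$\int_{[H]}\Theta_{|\Phi|}(hg)\,dh$ is therefore bounded for $g$ in a compact
set. For $\varphi\geq0$ and $\Phi\geq0$, unfolding gives
\begin{equation}\label{adjoint}
\int_{[G]}\varphi(g)\Theta_\Phi(g)\,dg
=\int_{H(\BA)\bs G(\BA)}\Phi(J_0\cdot g)\,\cP(\rho(g)\varphi)\,dg,
\end{equation}
where $\rho$ is right translation. Taking $\varphi=\Theta_\Phi$ proves square
integrability.

Smooth vectors of a fixed level satisfy an identity
$\varphi=\rho(f_1)\varphi+\rho(f_2)\rho(u)\varphi$, with fixed
$f_1,f_2\in C_c(G(\BA))$ and a fixed $u$ in the enveloping algebra. Thus, for
some $\Phi\geq0$,
$$
\int_{[H]}|\varphi|\le\int_{[G]}(|\varphi|+|\rho(u)\varphi|)\,\Theta_\Phi.
$$
The Cauchy-Schwarz inequality gives the second assertion. It also shows that
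\eqref{adjoint} holds for all smooth vectors $\varphi$ and all $\Phi$. \qed

\section{Proof of Theorem \ref{descent}}

Identify $\fg$ with $\mathrm{Sym}^2W$, where $xy$ acts by
$w\mapsto\la x,w\ra y+\la y,w\ra x$. For $J\in X$, the form
$B_J(x,y)=\la Jx,y\ra$ is alternating, and
\begin{equation}\label{xi}
\xi_J(x,y)=x(Jy)+(Jx)y
\end{equation}
commutes with $J$. So $\xi_J(x,y)\in\fh_J$.

Choose a symplectic $E$-basis of $(W,J_0)$, and let $e_1,\ldots,e_n$ be its
first half. Put $e_i'=J_0e_i$ and $W_j=Fe_1+\cdots+Fe_j$. For $x\in W_n$, write
$x=\sum x_je_j$. The vectors $e_i,e_i'$ form an $F$-basis of a Lagrangian, and
the $E$-span of the second half of the basis is a complementary Lagrangian. Let
$W'\cong W_n^\perp/W_n$ be spanned by the $e_i'$ and the corresponding vectors
of the dual basis, and put $G'=Sp(W')$. Let $U$ be the unipotent radical of the
stabilizer of the flag $(W_j)$, and let $R=G'\ltimes U$.

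We have $\fu=\sum_{j\le n}e_jW_j^\perp$. Its quotient by
$\sum_{j<n}e_jW_j^\perp$ is the Heisenberg algebra $e_nW'\oplus Fe_n^2$. Let
$\omega_\psi$ be the Weil representation with central character
$\exp(te_n^2)\mapsto\psi(t)$. We realize it on $\cS(\BA^n)$ in such a way that
$\phi\mapsto\phi(0)$ is invariant under all $\exp(te_ne_i')$. Let $\nu$ be the
representation of $\wt R(\BA)$ obtained by twisting $\omega_\psi$ by the
character $\psi(\sum_{j<n}u_{j,j+1})$, where $(u_{i,j})$ is the matrix of the
action on $W_n$. Put
$$
\vartheta^\phi(r)=\sum_{x\in F^n}\nu(r)\phi(x),\qquad
FJ^\phi(\varphi)(g)=\int_{[U]}\varphi(ug)\ol{\vartheta^\phi(ug)}\,du.
$$
The descent $\cD_\psi(\pi)$ is spanned by the $FJ^\phi(\varphi)$ with $\varphi$
a smooth vector of $\pi$.

Let $U^0$ be the normal subgroup of $R$ with Lie algebra
$\fu^0=\sum_{j<n}e_jW_j^\perp+Fe_n^2$. It acts in $\nu$ through the character
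$\psi\circ\kappa\circ\log$, where
\begin{equation}\label{kappa}
\begin{aligned}
\kappa(xw)&=x_j\la w,e_{j+1}\ra&&(x\in W_j,\ w\in W_j^\perp,\ j<n),\\
\kappa(xy)&=x_ny_n&&(x,y\in W_n).
\end{aligned}
\end{equation}

Let $N'\subset G'$ be the maximal unipotent subgroup attached to
$e_1',\ldots,e_n'$. Its elements are $\exp(\sum_{i\le j}b_{ij}e_i'e_j')m(z)$,
with $z\in GL_n$ upper unipotent. For $c\in F^*$, let $\psi_{N'}^c$ be the
character $\psi(cb_{nn}-\sum z_{j,j+1})$. Write $\cW^c_{\wt\varphi}$ for the
corresponding Whittaker function of a cusp form $\wt\varphi$. We call $\wt\pi$
\emph{$\psi^c$-generic} if these functions are not all zero.

Finally, let $X^0\subset X$ be the locally closed set of those $J$ for which
$W_n+JW_n$ is a Lagrangian.

\begin{lem}\label{orbit}
Let $k$ be $F$ or one of its completions. Then $X^0(k)=J_0\cdot R(k)$. If
$J\in X(k)$ is not in $X^0(k)$, then $\kappa$ is nonzero on $\fh_J\cap\fu^0$.
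\end{lem}

\begin{proof}
If $J\in X^0(k)$, then $e_1,\ldots,e_n$ extends to a symplectic
$E\otimes k$-basis of $(W\otimes k,J)$. So $J$ is conjugate to $J_0$ by an
element that fixes every $e_i$. Such an element lies in $R(k)$.

Now assume that $\kappa$ vanishes on $\fh_J\cap\fu^0$. We first show by
induction that $B_J$ vanishes on each $W_j$. This is clear for $j=1$. Suppose it
holds for some $j<n$. For $x,y\in W_j$ we have $Jx,Jy\in W_j^\perp$, so
$\xi_J(x,y)\in\fu^0$. By \eqref{kappa},
$$
x_jB_J(y,e_{j+1})+y_jB_J(x,e_{j+1})=0.
$$
Take $x=y=e_j$, and then $x=e_j$ with $y$ arbitrary. This shows that $B_J$
vanishes on $W_{j+1}$. Hence $W_n+JW_n$ is isotropic.

It remains to show that $W_n\cap JW_n=0$. Otherwise there are $j$ and $x$ with
$x,Jx\in W_j$ and $x_j\neq0$. Choose $j$ maximal.

Suppose that $j<n$. For $w\in(W_j+JW_j)^\perp$ we have $\xi_J(x,w)\in\fu^0$, so
$$
0=\kappa(\xi_J(x,w))=\la w,\ x_jJe_{j+1}+(Jx)_je_{j+1}\ra.
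$$
Therefore $Je_{j+1}\in W_{j+1}+JW_j$. So $J(e_{j+1}-y)\in W_{j+1}$ for some
$y\in W_j$, which contradicts the maximality of $j$.

Suppose that $j=n$. Then $\xi_J(x,x)$ and $\xi_J(x,Jx)$ lie in $\fu^0$. The
values of $\kappa$ on them are $2x_n(Jx)_n$ and $dx_n^2+(Jx)_n^2$, and these
cannot both vanish.
\end{proof}

Let $R_0=R\cap H$. Fix $\phi\in\cS(\BA^n)$ and $\wt\varphi\in\wt\pi$. For a
continuous function $\varphi$ of moderate growth on $[G]$, put
$$
\ell(\varphi)=\int_{[G']}FJ^\phi(\varphi)(g)\ol{\wt\varphi(g)}\,dg.
$$
Functions on $\wt{G}'(\BA)$ are also viewed as functions on $\wt R(\BA)$.

\begin{prop}\label{unfold}
We have the absolutely convergent expression
$$
\ell(\Theta_\Phi)=\int_{R_0(\BA)\bs R(\BA)}\Phi(J_0\cdot r)\,
\ol{\nu(r)\phi(0)\,\cW^{-d}_{\wt\varphi}(r)}\,dr.
$$
It is nonzero for some $\Phi,\phi,\wt\varphi$ if and only if $\wt\pi$ is
$\psi^{-d}$-generic.
\end{prop}

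\begin{proof}
The integral $\int_{[R]}\Theta_{|\Phi|}\,|\vartheta^\phi\wt\varphi|$ is finite,
since $\wt\varphi$ is rapidly decreasing and the other factors have moderate
growth. Split $X(F)$ into $U(F)$-orbits. The contribution of the orbit of $J$
contains the integral of $\ol{\vartheta^\phi}$ over $[U^0\cap H_J]$. By Lemma
\ref{orbit}, this is zero unless $J\in X^0(F)$. The remaining points form one
$R(F)$-orbit, so
$$
\ell(\Theta_\Phi)=\int_{R_0(\BA)\bs R(\BA)}\Phi(J_0\cdot r)
\int_{[R_0]}\ol{\vartheta^\phi(sr)\wt\varphi(sr)}\,ds\,dr.
$$

The group $R_0$ lies in the Siegel parabolic subgroup of $H$. Its elements are
$$
s=\exp\Big(\sum_{i\le j}a_{ij}(e_ie_j'+e_je_i')
+\sum_{i\le j}b_{ij}(d\,e_ie_j+e_i'e_j')\Big)\,m(z,z),
$$
where $m(z,z)$ acts by the same upper unipotent matrix $z$ on the $e_i$ and on
the $e_i'$. The subgroup $R_0\cap U$ is given by $b=0$ and $z=1$. It maps onto
the subgroup of the Heisenberg group generated by the $\exp(te_ne_i')$. So
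integration over $[R_0\cap U]$ turns $\vartheta^\phi(r)$ into $\nu(r)\phi(0)$.
Moreover $R_0/(R_0\cap U)=N'$, and
\begin{equation}\label{equiv}
\nu(sr)\phi(0)=\psi\Big(d\,b_{nn}+\sum z_{j,j+1}\Big)\nu(r)\phi(0)
=\psi_{N'}^{-d}(s)^{-1}\,\nu(r)\phi(0).
\end{equation}
This proves the formula.

Suppose that $\wt\pi$ is $\psi^{-d}$-generic. Choose $\phi$ and $\wt\varphi$
with $\phi(0)\cW^{-d}_{\wt\varphi}(1)\ne0$. The formula then pushes forward a
nonzero measure along the continuous injection
$R_0(\BA)\bs R(\BA)\to X(\BA)$. By absolute convergence, the result is a Radon
measure. By injectivity, it is nonzero. So it does not annihilate
$C_c^\infty(X(\BA))$.
\end{proof}

The following local statement is proved in the next section.

\begin{lem}\label{hecke}
Let $v$ be a finite place of odd residue characteristic, and suppose that
$\wt\pi_v$ is a constituent of $\wt I(\chi)$. Let $z$ be an element of the
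Bernstein center of $G(F_v)$, acting on $I(\chi)$ by the scalar $z(\chi)$. Then
$\ell(\Theta_{z\Phi})=z(\chi)\ell(\Theta_\Phi)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{descent}]
Let $f=f_\infty\otimes e_{K_f}$, where $f_\infty\in C_c^\infty(G(F_\infty))$
and $e_{K_f}$ is the idempotent of a compact open subgroup. There is a bound
$|\rho(f)\varphi(g)|\ll\|g\|^N\|\varphi\|_2$. So $\ell_f=\ell\circ\rho(f)$ is a
bounded functional on $L^2_H$.

For almost all $v$, each element $h$ of the spherical Hecke algebra of $G(F_v)$
acts on $K_f$-fixed vectors as an element of the Bernstein center. Let
$h(\chi_v)$ be its eigenvalue on the unramified vector of $I(\chi_v)$. By Lemma
\ref{hecke} and the density of the $\Theta_\Phi$,
\begin{equation}\label{eigen}
\ell_f(\rho(h)\varphi)=h(\chi_v)\,\ell_f(\varphi),\qquad\varphi\in L^2_H.
\end{equation}

Assume that $\wt\pi$ is $\psi^{-d}$-generic. By Proposition \ref{unfold}, we can
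choose $\phi,\wt\varphi$ and an approximate identity $f$ with $\ell_f\ne0$.
Write $\ell_f=\la\,\cdot\,,\varphi_0\ra$ with $\varphi_0\in L^2_H$. By
\eqref{eigen}, $\varphi_0$ is an eigenvector of almost all spherical Hecke
algebras. The continuous spectrum of $L^2([G])$ is a countable sum of direct
integrals of induced representations (\cite{MW95}). In each of them, the
induction parameters with a given Satake parameter at $v$ form a set of measure
zero. Hence $\varphi_0$ lies in the discrete spectrum. So $\ell_f$ is nonzero on
some irreducible $\pi\subset L^2_H$, and $\cD_\psi(\pi)$ is not orthogonal to
$\wt\pi$.

Conversely, suppose that such a $\pi$ is given. Then some $\ell_f$ is nonzero on
$\pi$, and hence on some $\Theta_\Phi$. By Proposition \ref{unfold}, $\wt\pi$ is
$\psi^{-d}$-generic. The unramified components of $\pi$ are determined by
\eqref{eigen}.
\end{proof}

\section{Proof of Lemma \ref{hecke}}

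In this section all groups and varieties stand for their $F_v$-points. The local
descent $\cD(\sigma)=(\sigma\otimes\ol\nu)_U$ is an exact functor from smooth
representations of $R$ to genuine representations of $\wt G'$. By
\cite[Theorem 6.3]{GRS11} (see also \cite[Proposition 4.1]{L13}),
\begin{equation}\label{localdescent}
\cD(I(\chi))\cong\wt I(\chi).
\end{equation}

Fix the data at the places other than $v$. Then $\ell(\Theta_\Phi)$ defines an
element of $\Hom_{\wt G'}(\cD(C_c^\infty(X)),\wt\pi_v)$. Replacing $\chi$ by a
Weyl conjugate does not change $z(\chi)$, so we may assume that
$\wt\pi_v\subset\wt I(\chi)$. It is enough to prove, for every $\chi$, that
\begin{equation}\label{Tz}
T\circ z=z(\chi)T\quad\text{for all }
T\in\Hom_{\wt G'}\big(\cD(C_c^\infty(X)),\wt I(\chi)\big).
\end{equation}

Let $X'$ be a locally closed $U^0$-stable subset of $X$ that is disjoint from
$X^0$. By Lemma \ref{orbit} and the localization principle of
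\cite[Section 6]{BZ76}, the twisted Jacquet module of $C_c^\infty(X')$ with
respect to $(U^0,\psi\circ\kappa\circ\log)$ is zero. We apply this to the
complement of the closure of $X^0$ and to the boundary of $X^0$. The
$(R_0\cap U)$-coinvariants of $\nu$ form a line, on which $R_0$ acts as in
\eqref{equiv}. Hence
$$
\cD(C_c^\infty(X))\cong\cD(C_c^\infty(R_0\bs R))
\cong\mathrm{ind}_{N'}^{\wt G'}\psi_{N'}^{-d},
$$
where the last space consists of genuine functions with compact support modulo
$N'$.

So the Hom space in \eqref{Tz} is a space of Whittaker functionals on the
contragredient of $\wt I(\chi)$. It is a line, spanned by the map $T_\chi$
obtained from the Jacquet integral, and $T_\chi$ is holomorphic in $\chi$ (see
\cite{Sz07}). Since $z(\chi)$ is also holomorphic, it suffices to prove
\eqref{Tz} for $\chi$ in a nonempty open set.

Let $P$ be the parabolic subgroup that defines $I(\chi)$. It stabilizes an
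isotropic flag with members of dimensions $2,4,\ldots,2n$. Let $\Pf_j(J)$ be the
Pfaffian of $B_J$ on the member of dimension $2j$. This is a nonzero regular
function on $X$, and it transforms under $P$ by the determinant on that member.
For $\mathrm{Re}(s_j)>0$, send $\Phi\in C_c^\infty(X)$ to the function
$$
g\mapsto\int_X\Phi(J\cdot g)\prod_{j=1}^n|\Pf_j(J)|^{s_j}\,dJ.
$$
This is a nonzero $G$-map $C_c^\infty(X)\to I(\chi)$, and $\chi$ ranges over an
open set as the $s_j$ vary.

Outside a proper analytic subset, $I(\chi)$ is irreducible, so this map is onto.
By exactness and \eqref{localdescent}, its descent is a nonzero multiple of
$T_\chi$. It satisfies \eqref{Tz}, because $z$ commutes with all $G$-maps. \qed

\section{Proof of Theorem \ref{main}}

We need two results. The first is proved in the next section.

\begin{thm}\label{cusp}
If $\pi\in\Pi(\tau)$ is cuspidal and distinguished, then
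$L(\frac12,\tau\otimes\eta)\neq0$.
\end{thm}

\begin{lem}\label{pseudo}
Let $\pi_0$ be a cuspidal representation of $Sp_{4n_0}(\BA)$, where
$n_0=n-n_1-\cdots-n_k$. Suppose that a pseudo-Eisenstein series attached to
$\tau_1\otimes\cdots\otimes\tau_k\otimes\pi_0$ has a nonzero $H$-period. Then
$\pi_0$ is distinguished, and
$L(\frac12,\tau_i)L(\frac12,\tau_i\otimes\eta)\ne0$ for $i\le k$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $P$ be the stabilizer
of an isotropic subspace $Y$ of dimension $2n_1$. Write the series as
$\sum_{\gamma\in P(F)\bs G(F)}\varphi(\gamma g)$. On
$GL(Y)(\BA)^1\times Sp(Y^\perp/Y)(\BA)$, each right translate of $\varphi$ is a
sum of products $\varphi_1\otimes\varphi_2$. Here $\varphi_1\in\tau_1$, and
$\varphi_2$ is a pseudo-Eisenstein series for the remaining datum.

The series of absolute values is bounded. So the period unfolds to a sum, over
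the $P(F)$-orbits of $J\in X(F)$, of integrals of translates of $\varphi$ over
$P_J(F)\bs H_J(\BA)$, where $P_J=P\cap H_J$. Put
$$
Y_1=Y\cap JY\subset Y_2=Y\cap(JY)^\perp.
$$
Both subspaces are stable under $P_J$.

\emph{Case 1: one of $Y_1,Y_2$ is nonzero and different from $Y$.} Let $Y'$ be
the first such subspace. If $Y'=Y_1$, take $x\in Y_1$ and $w\in Y^\perp$.
Otherwise take $x\in Y_2$ and $w\in Y$. In both cases $\xi_J(x,w)$ acts by zero
on $Y^\perp/Y$ and by $y\mapsto\la w,Jy\ra x$ on $Y$. These maps span
$\Hom(Y/Y',Y')$. So the normal unipotent subgroup of $P_J$ that acts trivially
on $Y'$, $Y/Y'$ and $Y^\perp/Y$ maps onto a unipotent radical in $GL(Y)$. The
term vanishes, since $\varphi_1$ is cuspidal.

\emph{Case 2: $Y_2=0$.} Then $B_J$ is nondegenerate on $Y$, and $Sp(Y,B_J)$ is a
direct factor of $P_J$ that acts trivially on $Y^\perp/Y$. Cusp forms on a
general linear group have no symplectic period (\cite{JR92}), so the term
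vanishes.

\emph{Case 3: $Y_1=0$ and $Y_2=Y$.} Then $Y\oplus JY$ is an isotropic
$E$-subspace. Consider the elements $\xi_J(x,w)$ with $x\in Y$ and
$w\in(Y+JY)^\perp$. They show that the unipotent radical of $P_J$ maps onto the
unipotent radical of the stabilizer of $JY$ in $Sp(Y^\perp/Y)$. A Levi subgroup
of $P_J$ contains $GL(Y)$, acting diagonally on $Y$ and $JY$. So the inner
integral pairs $\varphi_1$ with a constant term of $\varphi_2$. It vanishes,
because the self-dual representation $\tau_1$ does not occur in the cuspidal
datum of $\varphi_2$.

\emph{Case 4: $JY=Y$.} Then $P_J$ is a parabolic subgroup of $H_J$ with Levi
subgroup $GL_{n_1}(E)\times Sp_{2(n-n_1)}(E)$. The inner integral is the product
of the corresponding periods of $\varphi_1$ and $\varphi_2$.

Only Case 4 contributes, so both periods are nonzero for some choice of data. By
\cite[Theorem 1.8]{PWZ21}, a cuspidal representation of $GL_{2n_1}(\BA)$ with
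trivial central character and a nonzero $GL_{n_1}(E)$-period has a nonzero
central $L$-value. This applies to both $\tau_1$ and $\tau_1\otimes\eta$, since
$\eta\circ\det$ is trivial on $GL_{n_1}(\BA_E)$. The induction hypothesis
applies to $\varphi_2$.
\end{proof}

We combine the lemma with the decomposition of $L^2([G])$ by cuspidal data
(\cite{MW95}). Suppose that $\pi\in\Pi(\tau)$ has a nonzero projection to one of
the summands. Comparing Satake parameters, and using the uniqueness of isobaric
decompositions on $GL_{4n+1}$, we find the cuspidal support of this projection.
After renumbering, it is
\begin{equation}\label{support}
\tau_1|\cdot|^{1/2}\otimes\cdots\otimes\tau_k|\cdot|^{1/2}\otimes\pi_0,\qquad
\pi_0\in\Pi(\tau_{k+1}\boxplus\cdots\boxplus\tau_r).
\end{equation}
Pseudo-Eisenstein series are dense in each summand. So if the projection is not
orthogonal to $L^2_H$, then \eqref{adjoint} shows that Lemma \ref{pseudo}
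applies to some cuspidal realization of $\pi_0$.

\medskip
\noindent\textbf{Proof of Part (1).}
The representations $\tau_i\otimes\eta$ are distinct, of symplectic type, and
have nonzero central values. By the descent theorem
\cite[Theorem 3.1]{GRS11}, there is an irreducible genuine cuspidal
$\psi^{-d}$-generic representation $\wt\pi$ that lifts weakly to
$\tau\otimes\eta$ with respect to $\psi^{-d}$. Explicitly, if $\tau_v$ has Satake
parameter $(\chi_v,\chi_v^{-1})$, then for almost all $v$ the component
$\wt\pi_v$ is a constituent of the representation induced from
$\gamma_{\psi^{-d}}\cdot\chi_v\eta_v$. Since
$\gamma_{\psi^{-d}}=\gamma_{\psi^{-1}}\eta_v$, this induced representation is
$\wt I(\chi_v)$.

Theorem \ref{descent} gives an irreducible $\pi\subset L^2_H$ with the same
Satake parameters as the $I(\chi_v)$. These are the Satake parameters of
\eqref{param}. So $\pi$ is a distinguished member of $\Pi(\tau)$.

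Since $\pi\subset L^2_H$, no nonzero projection of $\pi$ is orthogonal to
$L^2_H$. If all $L(\frac12,\tau_i)$ vanish, then Lemma \ref{pseudo} forces $k=0$
in \eqref{support}. Hence $\pi$ is cuspidal.

\medskip
\noindent\textbf{Proof of Part (2).}
If $\pi$ is distinguished, then one of its projections is not orthogonal to
$L^2_H$. Lemma \ref{pseudo} gives $L(\frac12,\tau_i\otimes\eta)\neq0$ for
$i\le k$. Theorem \ref{cusp}, applied to $\pi_0$, gives the same for $i>k$. \qed

\section{Proof of Theorem \ref{cusp}}

Let $\pi\in\Pi(\tau)$ be cuspidal and distinguished. For a large finite set $S$
of places,
\begin{equation}\label{standard}
L^S(s,\pi\otimes\eta)
=L^S(s+\tfrac12,\tau\otimes\eta)\,L^S(s-\tfrac12,\tau\otimes\eta)\,L^S(s,\eta).
\end{equation}
Assume that $L(\frac12,\tau\otimes\eta)=0$. Then \eqref{standard} vanishes at
$s=1$, and it is finite and nonzero at $s=2$. We will deduce that $\pi$ is a
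theta lift from a quadratic space of dimension $4n+4$ that splits over $E$. We
will then show that such lifts are not distinguished.

For a quadratic space $V$ of even dimension, let $\omega_V$ be the Weil
representation of $G\times O(V)$. Let $\chi_V$ be the discriminant character,
and let $\BH$ be the hyperbolic plane.

\subsection{The local integrals}
Each $\pi_v$ is a constituent of a standard module whose exponents are less than
$1$. At finite places this follows from \cite[Section 7.2]{M09}. The following
argument applies at all places.

The exponents of the generic unitary representation $\tau_v$ lie in
$(-\frac12,\frac12)$. So the representation of $GL_{4n+1}(F_v)$ attached to
\eqref{param} has exponents in $(-1,1)$. Its twisted character is a combination
of twisted standard characters with the same bound, and likewise for each
summand of the local parameter. Endoscopic transfer preserves standard
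characters and their exponents. Now use the character identities
\cite[Theorem 2.2.1]{Ar13}, and Fourier inversion on the component group. They
express a sum of characters with positive coefficients, in which $\pi_v$ occurs,
in terms of standard characters with exponents less than $1$. This proves the
claim.

Let $a=\mathrm{diag}(a_1,\ldots,a_{2n},a_{2n}^{-1},\ldots,a_1^{-1})$ with
$|a_1|\ge\cdots\ge|a_{2n}|\geq1$. The modulus character of the Borel subgroup
satisfies $\delta_B^{1/2}(a)=\prod|a_i|^{2n+1-i}$. By the claim, the matrix
coefficients of $\pi_v$ are $O(\delta_B^{-1/2}(a)\prod|a_i|^e)$ for some $e<1$.
Those of $\omega_{V_v}$ are $O(\prod|a_i|^{-\dim V_v/2})$. Hence
\begin{equation}\label{li}
\int_{G(F_v)}\la\omega_{V_v}(g)\phi_1,\phi_2\ra\,
\ol{\la\pi_v(g)u_1,u_2\ra}\,dg
\end{equation}
converges absolutely when $\dim V_v\geq4n+2$. By the same estimate, the local
doubling zeta integral of $\pi_v$ converges for $\mathrm{Re}(s)\ge\frac12$. Call
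$V_v$ \emph{good} if \eqref{li} is not identically zero.

We use two known facts.
\begin{enumerate}
\item[(a)] The degenerate principal series of the doubled group, at $s=\frac12$
and with character $\eta_v$, is spanned by the Siegel-Weil sections of the
spaces of dimension $4n+2$ and character $\eta_v$ (Kudla-Rallis and Lee-Zhu; see
\cite{GQT14}). On these sections the doubling integral is \eqref{li}.
\item[(b)] Suppose that $\pi_v$ has nonzero theta lifts to two spaces with the
same discriminant character that lie in different Witt towers. Then their
dimensions add up to at least $8n+4$ (\cite{KR05}, \cite{SZ15}).
\end{enumerate}

\begin{lem}\label{space}
There is a quadratic space $V$ over $F$, of dimension $4n+2$ and with
$\chi_V=\eta$, such that $V\otimes E$ is split and all $V_v$ and $V_v\oplus\BH$
are good. The theta lifts of $\pi$ to the smaller members of its Witt tower are
zero.
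\end{lem}

\begin{proof}
The doubling integral is nonzero on suitable sections supported in the open
orbit. By (a), there is at each place a good $V_v$ of dimension $4n+2$ and
character $\eta_v$. By the unramified computation, we may take the unramified
space at almost all places.

We check that $V_v$ splits over $E_v$. If $v$ is finite and nonsplit, then $V_v$
is the sum of $\BH^{2n}$ and a multiple of the norm form of $E_v$. So it splits
over $E_v$. If $E_v=\BC$, there is nothing to prove.

Let $v$ split in $E$, so that $H(F_v)=Sp(W^+)\times Sp(W^-)$. The representation
$\omega_{\BH^{2n}}$ is the permutation action on $\cS(W_v^{2n})$. The orbit of a
symplectic basis of $W^+$ is closed in $W_v^{2n}$, and its stabilizer is
$Sp(W^-)$. The global period embeds $\pi_v$ in the bounded functions on this
orbit. Integration over the orbit shows that $\pi_v$ has a nonzero theta lift to
$\BH^{2n}$. Since $4n+(4n+2)<8n+4$, fact (b) shows that $V_v$ is split.

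Next, choose an inert finite place $v_0$ at which all data are unramified. Then
$\pi_{v_0}$ is the unique irreducible quotient of a principal series induced
from the $2n$ characters $\chi_i^{\pm1}|\cdot|^{1/2}$, suitably ordered, since
all of them have positive exponent. So $\pi_{v_0}$ is invariant under
conjugation by similitudes. Conjugation by a similitude whose multiplier is a
uniformizer $\varpi$ replaces $\omega_{V_{v_0}}$ by $\omega_{\varpi V_{v_0}}$.
The two spaces have opposite Hasse invariants, and both are good.

We choose between them so that the product formula holds. This gives a global
space $V$, and $V\otimes E$ is split by the Hasse-Minkowski theorem. Both towers
at $v_0$ have a nonzero lift in dimension $4n+2$. By (b), neither has one in
dimension at most $4n$. This proves the last assertion.

Finally, $\omega_\BH$ is the permutation action on $\cS(W_v)$. Choose
$\phi_3,\phi_4\in\cS(W_v)$ with $\int\phi_3=\phi_4(0)=1$. The matrix
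coefficients $\int\phi_3(g^{-1}x)\ol{\phi_4(tx)}\,dx$ are uniformly bounded, and
they tend to $1$ as $t\to0$. By dominated convergence, $V_v\oplus\BH$ is good.
\end{proof}

\subsection{The first occurrence}
We recall the Rallis inner product formula of \cite{GQT14}. Consider a member of
the tower of $V$ of dimension $m\in\{4n+2,4n+4\}$, and suppose that the lifts of
$\pi$ to all smaller members vanish. Then the lift to this member is cuspidal.
The inner product of two lifts of factorizable data is a nonzero constant times
$$
L^S(\tfrac m2-2n,\pi\otimes\eta)\prod_{v\in S}Z_v,
$$
where $Z_v$ is the integral \eqref{li}.

By Lemma \ref{space} and \eqref{standard}, the lift of $\pi$ to $V$ is zero. The
lift to $V'=V\oplus\BH$ is then nonzero and cuspidal. In this situation, lifting
back to $G$ recovers $\pi$, by a theorem of M\oe glin (\cite{M97}). So $\pi$ is
spanned by forms
$$
\theta(\phi,f)(g)=\int_{[O(V')]}\theta_\phi(g,h)\ol{f(h)}\,dh,
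$$
where $f$ is a cusp form and $\theta_\phi$ is the theta kernel.

\subsection{Vanishing of the period}
The symplectic space $W\otimes_FV'$ is obtained by restriction of scalars from
$(W,J_0)\otimes_EV_E'$, where $V'_E=V'\otimes E$. So the restriction of
$\theta_\phi$ to $H\times O(V')$ is also the restriction of the theta kernel of
the dual pair $Sp_{2n}\times O(V_E')$ over $E$.

The space $V'_E$ is split, of Witt index $2n+2$. Since $2n<(2n+2)-1$, this pair
lies in the first term range of the regularized Siegel-Weil formula. We use that
formula in the following form (see \cite[Section 1]{GQT14} and the references
there). There is a regularizing operator $z$ for $H$, acting on constants by a
nonzero scalar $z(1)$, such that $\theta_{z\phi}$ is rapidly decreasing on
$[H]$. Moreover,
$$
\mathcal E(h)=\int_{[H]}\theta_{z\phi}(g,h)\,dg
$$
is a constant multiple of a Laurent coefficient of a Siegel Eisenstein series on
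$O(V_E')$. By Fubini's theorem,
\begin{equation}\label{seesaw}
z(1)\,\cP(\theta(\phi,f))=\cP(\theta(z\phi,f))
=\int_{[O(V')]}\mathcal E(h)\ol{f(h)}\,dh.
\end{equation}

We claim that every Siegel Eisenstein series on $O(V'_E)$ is orthogonal to the
cusp forms on $O(V')$. For large $\mathrm{Re}(s)$, we unfold it as a sum over the
$O(V')(F)$-orbits of maximal isotropic subspaces $\Lambda\subset V_E'$. Let
$\ol\Lambda$ be the Galois conjugate of $\Lambda$.

Suppose that $\Lambda\cap\ol\Lambda=0$. The operator that equals $\sqrt d$ on
$\Lambda$ and $-\sqrt d$ on $\ol\Lambda$ is then defined over $F$ and
skew-adjoint. It exhibits $V'$ as an orthogonal sum of $2n+2$ multiples of the
norm form of $E$. This gives $\chi_{V'}=\eta^{2n+2}=1$, whereas
$\chi_{V'}=\eta$.

Hence $\Lambda\cap\ol\Lambda=Y\otimes E$ for a nonzero isotropic subspace
$Y\subset V'$. Let $N_Y$ be the unipotent radical of the stabilizer of $Y$ in
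$O(V')$. Since $Y_E\subset\Lambda\subset Y_E^\perp$, the group $N_Y$ is a normal
subgroup of the stabilizer of $\Lambda$ in $O(V')$, and the section is invariant
under it. So each orbit contributes zero, by the cuspidality of $f$. The claim
follows by meromorphic continuation.

By \eqref{seesaw}, $\cP$ vanishes on $\pi$. This contradiction proves Theorem
\ref{cusp}. \qed

\section{Classes of Real Multiplication Cycles}

In this section we prove Theorem \ref{hodge}. From now on $F=\BQ$, $d>0$, and
Lie algebras are complexified. Choose a positive complex structure $I$ on
$W_\BR$ that commutes with $J_0$. Let $K\cong U(2n)$ be its centralizer, and let
$\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition. Put
$K_H=K\cap H(\BR)\cong U(n)\times U(n)$. We have $\dim\fp=2n(2n+1)$ and
$\dim(\fp\cap\fh)=2n(n+1)$.

Let $\cF$ be the variety of isotropic flags $F_1\subset\cdots\subset F_n$ in
$W_\BC$ with $\dim F_j=2j$. The closed $K_\BC$-orbits $Q\subset\cF$ consist of
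$I$-stable flags. They are indexed by the multiplicities $p_j\in\{0,1,2\}$ of
the eigenvalue $\sqrt{-1}$ of $I$ on $F_j/F_{j-1}$. A point of $Q$ gives a
parabolic subalgebra $\fq=\mathfrak l\oplus\fu$ that is stable under the Cartan
involution, with Levi subgroup $\prod U(p_j,2-p_j)$. Put $A(Q)=A_\fq(\lambda)$.
Let $Q^0$ be the orbit with all $p_j=1$, and put $A^0=A(Q^0)$.

For $\tau\in\cT_\lambda$, the archimedean packet of \eqref{param} consists of
the $A(Q)$, each occurring once (\cite{AMR18}). By \cite{VZ84}, the
$(\fg,K)$-cohomology of a module $A_\fq(\lambda)\otimes\BV_\lambda$ begins in
degree
\begin{equation}\label{degree}
\dim(\fu\cap\fp)=n(2n+1)-\tfrac12\dim(\mathfrak l\cap\fp),
\end{equation}
and it is a line in that degree. So among the $A(Q)$, only $A^0$ contributes in
degree $2n^2$. Its contribution has type $(n^2,n^2)$. The $p$-adic packets are
multiplicity free (\cite{M11a}). Arthur's multiplicity formula therefore gives
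the multiplicity free decomposition
\begin{equation}\label{Htau}
\cH_\tau=\bigoplus_{\pi\in\Pi(\tau),\ \pi_\infty=A^0}\pi_f.
\end{equation}
Each $\pi_f$ determines $\tau$, so these $\pi_f$ occur nowhere else in the
semisimple module $\cH$.

The following lemma is proved in the next section.

\begin{lem}\label{arch}
Let $\iota:A(Q)\to C^\infty(X(\BR))$ be a nonzero $(\fg,K)$-map. Then $Q=Q^0$.
Moreover, let $\omega\in\Hom_K(\wedge^{2n(n+1)}\fp\otimes\BV_\lambda,A^0)$ be
nonzero, and let $\mathbf e$ span $\wedge^{2n(n+1)}(\fp\cap\fh)$. Then
$u_0=\omega(\mathbf e\otimes v_{J_0})$ satisfies $\iota(u_0)(J_0)\neq0$.
\end{lem}

\noindent\textbf{Proof of Part (1).}
Choose an $H(\BR)$-invariant Thom form for the symmetric space of $H(\BR)$ in
$\mathfrak H$, with compact support modulo $H(\BR)$. Its product with $v_{J_0}$
is an element
$$
t\in\big(C_c^\infty(X(\BR))\otimes\wedge^{2n^2}\fp^*\otimes\BV_\lambda\big)^K.
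$$
For $\Phi_f\in C_c^\infty(X(\BA_f))$ and small $\Gamma$, the series
$\Theta_{t\otimes\Phi_f}$ is a closed form on $\Gamma\bs\mathfrak H$. It
represents the cycle
$$
Z(\Phi_f)=\sum_{J\in X(\BQ)/\Gamma}\Phi_f(J)\,Z_J\otimes v_J.
$$
By strong approximation for $H$, each $Z_J\otimes v_J$ is of this form.

The form $\Theta_{t\otimes\Phi_f}$ is square-integrable, by Proposition
\ref{l2}. We define $[Z(\Phi_f)]\in\cH$ to be its harmonic projection. The
difference of the two forms is an $L^2$-limit of exact forms of compact support.
So it pairs trivially with closed forms of compact support, and the two forms
have the same de Rham class. The map $\Phi_f\mapsto[Z(\Phi_f)]$ is
$G(\BA_f)$-equivariant, with image $\cZ_E$.

Let $\pi$ occur in \eqref{Htau}, and let $\varphi_f\in\pi_f$. Then
$\omega\otimes\varphi_f$ is a square-integrable harmonic form of complementary
degree. We unfold its pairing with $\Theta_{t\otimes\Phi_f}$ by \eqref{adjoint}.
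Contracting with $v_{J_0}$ and averaging over $[H]$ gives a closed
$H(\BR)$-invariant form on $\mathfrak H$. The defining property of the Thom form
applies to such a form, as one sees by dividing by a cocompact lattice of
$H(\BR)$. Up to a nonzero constant, we obtain
$$
\la[Z(\Phi_f)],\omega\otimes\varphi_f\ra
=\int_{H(\BA_f)\bs G(\BA_f)}\Phi_f(J_0\cdot g)\,
\cP(u_0\otimes\pi_f(g)\varphi_f)\,dg.
$$

If this is nonzero, then $\pi$ is distinguished. Conversely, let
$\pi\in\Pi(\tau)$ be distinguished. For some $\varphi_f$, the formula
$\iota(u)(J_0\cdot g)=\cP(\pi_\infty(g)u\otimes\varphi_f)$ defines a nonzero map
as in Lemma \ref{arch}. So $\pi_\infty=A^0$ and
$\cP(u_0\otimes\varphi_f)\neq0$. The pairing is then nonzero for a suitable
$\Phi_f$ of small support.

This pairing detects the component of $[Z(\Phi_f)]$ in $\ol\pi_f$, and $\ol\pi$
is distinguished if and only if $\pi$ is. Part (1) now follows from \eqref{Htau}
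and Theorem \ref{main}.

\medskip
\noindent\textbf{Proof of Part (2).}
The parameter of $\tau_p$ has the form $\bigoplus(\chi_i\oplus\chi_i^{-1})$. So
the good parity part of the local Arthur parameter is the trivial character. The
local packet then consists of the single irreducible representation induced from
$\bigotimes\chi_i\circ\det_{GL_2}$ (\cite[Section 5]{M11b}). Thus \eqref{Htau}
has at most one summand, and Part (1) applies.

\medskip
\noindent\textbf{Proof of Part (3).}
Let $\pi$ contribute to $\cH$. Its archimedean Arthur parameter has the
infinitesimal character of $\BV_\lambda$, so it is an Adams-Johnson parameter.
By \cite{AMR18}, its packet consists of modules $A_\fq(\lambda)$ whose complex
Levi subalgebra $\mathfrak l$ is prescribed by the parameter and fixes
$\lambda$.

The hypothesis on the $k_i$ gives $\mathfrak l\subset\mathfrak{gl}_2^n$. By
\eqref{degree}, a contribution in degree $2n^2$ forces
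$\mathfrak l=\mathfrak{gl}_2^n$. Hence the Arthur $SL_2$ of $\pi$ has partition
$[2^{2n}1]$. The one-dimensional summand of the global parameter is trivial, by
the determinant condition. So the parameter has the form \eqref{param}, with
$\tau\in\cT_\lambda$. \qed

\section{Proof of Lemma \ref{arch}}

We use the duality of Flensted-Jensen (\cite{FJ80}) together with localization,
as in the work of Bien (\cite{B90}). Invariant functionals that are nonzero on
cohomology were constructed in \cite{TW89} and \cite{S19}. Here we need this
property for every invariant functional.

Let $c$ be complex conjugation on $W_\BC$, and put $\mathbf j=cIJ_0/\sqrt d$.
This operator is antilinear, and $\mathbf j^2=-1$. Its centralizer
$G^\sharp\cong Sp(n,n)$ in $G(\BC)$ is the real form dual to $X(\BR)$. The
subgroup $H^\sharp=H(\BC)\cap G^\sharp$ is maximal compact. The
$\mathbf j$-stable flags form a real form $\cF^\sharp$ of $\cF$, which is the
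variety of minimal parabolic subgroups of $G^\sharp$.

The operator $\mathbf j$ interchanges the two eigenspaces of $I$. So $Q$ meets
$\cF^\sharp$ only if $Q=Q^0$. The intersection $Q^\sharp=Q^0\cap\cF^\sharp$ is a
real form of $Q^0$. It is the variety of complete isotropic flags in one
eigenspace of $I$, for the Hermitian form $\la x,\mathbf jy\ra$ of signature
$(n,n)$. In particular, $K_H$ acts transitively on $Q^\sharp$.

By \cite[Theorem 2.3]{FJ80}, the $K$-finite smooth functions on $X(\BR)$ embed
$\fg$-equivariantly in $C^\infty(H^\sharp\bs G^\sharp)$, and the embedding
preserves values at the base point. For this classical symmetric space, all
invariant differential operators come from the center of $U(\fg)$. So the image
of $\iota$ lies in one joint eigenspace, determined by the infinitesimal
character of $\BV_\lambda$.

Let $\cL$ be the line bundle on $\cF$ with $H^0(\cF,\cL)=\BV_\lambda$. Its
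parameter is dominant. By \cite{KKMOOT}, the Poisson transform identifies the
eigenspace with the space of hyperfunction sections of $\cL$ on $\cF^\sharp$. We
obtain an injective $\fg$-map $\beta$ from $A(Q)$ to this space. In the
$H^\sharp$-invariant trivializations of $\cL$ and of the density bundle,
\begin{equation}\label{poisson}
\iota(u)(J_0)=\int_{\cF^\sharp}\beta(u).
\end{equation}

Let $\cD_\cL$ be the sheaf of differential operators on $\cL$. We use the
following facts from localization theory (\cite{HMSW87}, \cite{B90}). The
variety $\cF$ is $\cD_\cL$-affine, and $U(\fg)$ maps onto $\Gamma(\cF,\cD_\cL)$.
We have $A(Q)=\Gamma(\cF,\cM)$, where $\cM$ is the algebraic local cohomology
sheaf of $\cL$ along $Q$. Depending on conventions, this labelling may replace
each $p_j$ by $2-p_j$, which does not affect $Q^0$. The lowest $K$-type consists
of the sections that are annihilated by the ideal of $Q$.

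It follows that $\beta$ extends to a map of $\cD_\cL$-modules from the
analytification of $\cM$, restricted to $\cF^\sharp$, to the sheaf of
hyperfunction sections of $\cL$. So every $\beta(u)$ is supported on
$Q\cap\cF^\sharp$. Since $\beta\neq0$, we get $Q=Q^0$.

Now let $u$ be a nonzero $K_H$-fixed vector in the lowest $K$-type. Then
$\beta(u)$ is annihilated by the ideal of $Q^\sharp$, so it is the direct image
of a hyperfunction on $Q^\sharp$. It is nonzero and invariant under the
transitive group $K_H$. Hence it is a nonzero multiple of the invariant measure
on $Q^\sharp$. By \eqref{poisson}, $\iota(u)(J_0)\ne0$.

The vector $u_0$ is fixed by $K_H$, and it lies in the lowest $K$-type by
\cite{VZ84}. It remains to show that $u_0\neq0$. Take $\fq\in Q^\sharp$, and let
$v_\fq$ span the $\fq$-stable line in $\BV_\lambda$. Both $A^0$ and
$\BV_\lambda$ are self-dual. By \cite{VZ84}, $\omega$ is given by pairing with
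the irreducible $K$-submodule of $\wedge^{2n^2}\fp\otimes\BV_\lambda$ generated
by $\wedge^{2n^2}(\fu\cap\fp)\otimes v_\fq$. So it suffices to check that
$$
\mathbf e\wedge\big(\wedge^{2n^2}(\fu\cap\fp)\big)\neq0
\qquad\text{and}\qquad\la v_{J_0},v_\fq\ra\neq0.
$$
The Iwasawa decomposition of $G^\sharp$ gives $\fu\cap\fh=0$ and
$\fg=\fh+\fq$. The first equality gives the first condition. The second gives
$\BV_\lambda=U(\fh)v_\fq$, so a nonzero $\fh$-invariant functional cannot vanish
on $v_\fq$. This proves Lemma \ref{arch}, and with it Theorem \ref{hodge}. \qed

\end{document}
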